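# Global regularity and sharp infinite-time blow-up rates for the half-harmonic map flow into $\mathbb S^1$

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the half-harmonic map flow from $\mathbb R$ or $\mathbb S^1$ into $\mathbb S^1$ is global and smooth for all initial data of finite energy, as conjectured by Sire, Wei and Zheng. On $\mathbb R$ we describe the long-time behaviour of every such solution. We construct solutions that blow up in infinite time at arbitrary prescribed points, and we give a sharp criterion for the possible rates. The exponential rate stated by Sire, Wei and Zheng does not occur. The main new tool is a monotonicity formula for the Hankel operator of the solution.

## 1. Introduction

Regard $\mathbb S^1$ as a subset of $\mathbb C$ and let $\Lambda=(-\Delta)^{1/2}$. The half-harmonic map flow is

$$u_t=-\Lambda u+e(u)u,\qquad e(u)(x)=\frac1{2\pi}\int_{\mathbb R}\frac{|u(x)-u(x')|^2}{(x-x')^2}\,dx',\qquad u(0)=u_0. \tag{1}$$

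It is the gradient flow of $E(u)=\frac12\|\Lambda^{1/2}u\|_2^2$, whose critical points were introduced by Da Lio and Rivière [4].

Put $b(x)=\frac{x-i}{x+i}$. The finite-energy stationary solutions are the Blaschke products $c\prod_{j=1}^d b\big(\frac{x-\xi_j}{\mu_j}\big)$, with $|c|=1$ and $\mu_j>0$, and their conjugates [12]. In the notation of [13], the basic bubble is $\omega=ib$ and $\omega_\infty=i$.

### Previous results

Sire, Wei and Zheng [13] state that, for distinct points $q_1,\dots,q_k$, there is a solution

$$u=\omega_\infty+\sum_{j=1}^k\Big(\omega\Big(\frac{x-\xi_j(t)}{\mu_j(t)}\Big)-\omega_\infty\Big)+\vartheta(x,t),\qquad \xi_j\to q_j,\quad 0<\mu_j\to0, \tag{2}$$

where $\vartheta\to0$ uniformly away from the $q_j$ and the $\mu_j$ decay exponentially. They conjecture that finite-time blow-up does not occur.

Global regularity was known for small data, by work of Melcher–Sakellaris [11], Wettstein [16] and Koch–Melcher [9]. For large data on the circle, Wettstein [17] and Struwe [14] constructed global weak solutions. Struwe's solutions are smooth away from finitely many points, and he asked whether singular points occur. In December 2026, [10] lists finite-time singularity formation as open even for the target $\mathbb S^1$.

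### New results

Let $E(u_0)<\infty$. A *solution* on $[0,T]$ is an $\mathbb S^1$-valued distributional solution of (1) with $u-u_0\in C([0,T];H^{1/2})$ and $u_x\in L^2(\mathbb R\times(0,T))$. Let $d\in\mathbb Z$ be the degree of $u_0$ (see §3). Conjugation preserves (1) and reverses the degree, so **we assume $d\ge0$ throughout**.

**Theorem 1 (no finite-time blow-up).** For every $u_0:\mathbb R\to\mathbb S^1$ of finite energy, (1) has a unique global solution, and it is smooth for $t>0$. Moreover $\int_0^\infty t\|u_t\|_\infty^2\,dt<\infty$, and as $t\to\infty$,

$$E(u(t))\to\pi d,\qquad t\|u_t\|_\infty\to0,\qquad \|\partial_x^nu\|_\infty\le \exp\big(o(\sqrt{\log t})\big)\quad(n\ge1).$$

**Theorem 2 (asymptotics).** For each such solution there are a Blaschke product $B$ of degree $d$ and automorphisms $M_t$ of the unit disc with the following properties.

- (a) $u(t)-M_t\circ B\to0$ in $C^\infty_{\rm loc}$ and uniformly on $|x|\le t$.
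- (b) If $u_0$ has a limit as $|x|\to\infty$, the convergence is uniform on $\mathbb R$.
- (c) If $\int|u_0-c|(1+|x|)^{-1}dx<\infty$ for some constant $c$, then $u(t)$ converges in $C^\infty_{\rm loc}$ to a Blaschke product of degree $d$.

**Theorem 3 (infinite-time blow-up with sharp rates).** Let $q_1,\dots,q_k$ be distinct. Let $\Phi\in C^1([0,\infty))$ be nondecreasing and unbounded, and put $\mu(t)=e^{-\Phi(\log t)}$.

- (a) If $\Phi'\in L^2$, there is a smooth $u_0$, with energy arbitrarily close to $\pi k$, whose solution has the form (2) with
$$\|\vartheta(t)\|_{L^\infty(\mathbb R)}\to0,\qquad \mu_j(t)/\mu(t)\to c_j\in(0,\infty).$$
- (b) If a finite-energy solution has the form (2) with $\|\vartheta(t)\|_\infty\to0$, then $\log(1/\mu_j)=o(\sqrt{\log t})$. If also $\mu_1=O(\mu)$ and $\Phi$ is concave, then $\Phi'\in L^2$.

For example, the rate $\exp(-(\log t)^\beta)$ with $\beta>0$ occurs if and only if $\beta<1/2$.

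**Theorem 4 (the circle).** For every $u_0\in H^{1/2}(\mathbb S^1;\mathbb S^1)$ of degree $d$, Struwe's solution is smooth for all $t>0$. It converges exponentially fast, in every $C^n$, to a Blaschke product of degree $d$ in the disc.

Theorem 3(b) conflicts with the exponential rate in [13], and the reason can be located. In §§3.3 and 3.5 of the arXiv version, the exponent $\kappa_0$ is an integral of difference quotients of $Z_0^*=\lim_{t\to\infty}Z^*(t)$, where $Z^*$ is a small solution of $Z_t^*=-\Lambda Z^*$. Bounded solutions of this equation satisfy $\|Z^*_x\|_\infty=O(1/t)$. Hence $Z_0^*$ is constant and $\kappa_0=0$. Allowing infinite energy does not help:

**Proposition 5.** There is $\epsilon_0>0$ with the following property. Let $u\in C([0,\infty);C_b^2)$ be an $\mathbb S^1$-valued solution of (1), possibly of infinite energy. If $u$ has the form (2) with $\limsup\|\vartheta(t)\|_\infty<\epsilon_0$, then $\mu_j(t)\ge c/t$ for some $c>0$ and all large $t$.

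**Sources of ideas.** Hankel and Toeplitz operators give conserved spectra for the cubic Szegő equation (Gérard–Grellier [6]) and for half-wave maps (Gérard–Lenzmann [7]). Here they give a Lyapunov function. It plays the role of Topping's repulsion between holomorphic and antiholomorphic bubbles [15].

Two further ideas have precedents in the work of Gustafson, Nakanishi and Tsai [8] on equivariant harmonic map flow near the minimal energy. One is to use a $\bar\partial$-derivative as the unknown. The other is to drive concentration by a slowly decaying tail.

**Notation.** Let $D=-i\partial_x$ and $[u]_r=\|\Lambda^ru\|_2$. Let $\Pi$ be the projection onto positive frequencies. Elements of the Hardy space $\mathcal H=\Pi L^2$ are identified with their holomorphic extensions to the upper half-plane $\mathbb C_+$. Standard facts on Hardy spaces are in [5]. Sobolev spaces are denoted by $H^r$. In $M_t$, $B_t$ and $W_t$ the subscript is a parameter, not a derivative.

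## 2. Local theory

For $r\ge1$, let $Y^r$ be the Banach algebra with norm $\|u\|_\infty+[u]_{1/2}+[u]_r$.

**Lemma 6.** Each finite-energy $u_0$ has a unique solution on a maximal interval $[0,T_*)$.

- (a) The solution is smooth for $t>0$ and lies in $C^1((0,T_*);Y^r)$ for all $r$. It satisfies $E(u(t))+\int_0^t\|u_t\|_2^2=E(u_0)$.
- (b) If $T_*<\infty$, then $\|u_x(t)\|_2\to\infty$ as $t\uparrow T_*$.
- (c) If $\|u_x\|_2^2\le K$ on $[t-1/K,t]\subset(0,T_*)$, then $\|\partial_x^nu(t)\|_\infty\le C(n,E(u_0))K^n$.
- (d) For data in $Y^r$, the solution depends continuously on the data in $C([0,T];Y^r)$, for $T<T_*$.

*Proof.* Write $\delta_hu=u(\cdot+h)-u$ and
$$e(u,v)=\frac1{2\pi}\int \operatorname{Re}(\delta_hu\,\overline{\delta_hv})\,h^{-2}dh.$$
Hardy's inequality and the embedding $\dot H^{1/4}\subset L^4$ give, respectively,
$$\|e(u,v)\|_\infty\le C[u]_1[v]_1,\qquad \|e(u,v)\|_2\le C[u]_{3/4}[v]_{3/4}.$$

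Let $\|u\|_X=\|u\|_{L^2_T\dot H^1}+\|u\|_{L^4_T\dot H^{3/4}}$. The Duhamel operator maps $L^1_TL^\infty$ to $L^\infty$, and $L^2_TL^2$ to $C_T\dot H^{1/2}\cap X$, with bounds independent of $T$. Also $\|e^{-t\Lambda}u_0\|_X\to0$ as $T\to0$. So the Duhamel map of (1) is a contraction on $\{\|u\|_\infty\le2,\ \|u\|_X\le\delta\}$ for small $\delta$ and $T$. Every solution lies in this set for a short time, which gives uniqueness.

The function $\nu=|u|^2-1\in C_TL^2\cap L^2_TH^1$ solves $\nu_t+\Lambda\nu=2e(u)\nu$, with $e(u)\in L^1_TL^\infty$ and $\nu(0)=0$. The $L^2$ energy estimate gives $\nu=0$.

For regularity, use
$$\|\delta_hu\|_{H^{r-3/4}}\le C\min(|h|^{3/4},|h|^{1/2})\|u\|_{Y^r},\qquad \|\delta_hu\|_\infty\le C\min(|h|^{1/2},1)\|u\|_{Y^r}.$$
The product estimate in $H^{r-3/4}\cap L^\infty$, and the fact that $Y^r$ multiplies $H^{r-3/4}$, yield
$$\|e(u,v)w\|_{H^{r-3/4}}\le C\|u\|_{Y^r}\|v\|_{Y^r}\|w\|_{Y^r}.$$
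For $t\le1$, the operator $e^{-t\Lambda}:H^{r-3/4}\to H^{r+1/8}$ has norm $O(t^{-7/8})$. Thus (1) is locally well posed in $Y^r$ by contraction, and a bound in $Y^r$ on a time interval gives a bound in $Y^{r+1/8}$ away from its left endpoint. Iteration and the scaling $u(x/K,t/K)$ give (c).

By scaling, the $Y^1$ solution starting at time $t$ exists for time at least $c/\|u_x(t)\|_2^2$, with $c=c(E(u_0))$. If it breaks down at time $T$, then $\|u_x(t)\|_2^2\ge c/(T-t)$. This is not integrable, so $T$ cannot be smaller than $T_*$. Since $u(t)\in Y^1$ for almost every $t$, we obtain the regularity in (a), and also (b) and (d). The energy identity follows by differentiating $E$. ∎

## 3. The Hankel operator

Let $U$ be the harmonic extension of $u$, so $|U|\le1$. Our main unknown is the holomorphic function

$$g(z)=-i\partial_z\overline U=-\frac1{2\pi}\int\frac{\overline{u(x)}}{(x-z)^2}\,dx. \tag{3}$$

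Its boundary value is $\Pi D\bar u=\frac12(\Lambda+D)\bar u$. It vanishes when $u$ is a Blaschke product.

Since $e(u)=\operatorname{Re}(\bar u\Lambda u)$, equation (1) reads $u_t=i\operatorname{Im}(u\Lambda\bar u)\,u$. The function $uD\bar u$ is real, so

$$u_t=2i\operatorname{Im}(ug)\,u=gu^2-\bar g. \tag{4}$$

For $u$ of finite energy, define the antilinear Hankel operator and the Toeplitz operator on $\mathcal H$ by
$$\Gamma_uf=\Pi(\bar u\bar f),\qquad T_uf=\Pi(uf).$$
Then $uf=\overline{\Gamma_uf}+T_uf$. Hence $\Gamma_u^2+T_u^*T_u=I$, and also $T_u^*=T_{\bar u}$. In Fourier variables,
$$\widehat{\Gamma_uf}(\eta)=\frac1{2\pi}\int_0^\infty\widehat{\bar u}(\eta+\zeta)\,\overline{\hat f(\zeta)}\,d\zeta,\qquad \|\Gamma_u\|_{HS}^2=\frac1{4\pi^2}\int_0^\infty \eta\,|\widehat{\bar u}(\eta)|^2d\eta.$$

The operator $\Gamma_u$ is compact, self-adjoint for the real inner product, and anticommutes with $i$. So there are numbers $1\ge s_1\ge s_2\ge\dots>0$ and an orthonormal basis $(f_j)$ of $(\ker\Gamma_u)^\perp$ with $\Gamma_uf_j=s_jf_j$. If $\Gamma_u=0$ we set $s_1=0$. In all cases

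$$s_1=\|\Gamma_u\|=\max_{f\in\mathcal H,\ \|f\|_2=1}\operatorname{Re}\int uf^2. \tag{5}$$

The degree of $u$ is
$$\deg u=\frac1{4\pi^2}\int\eta|\hat u|^2d\eta=\|\Gamma_{\bar u}\|_{HS}^2-\|\Gamma_u\|_{HS}^2.$$
Since $T_u^*T_u$ and $T_uT_u^*$ have the same nonzero eigenvalues,

$$\deg u=\dim\ker T_{\bar u}-\dim\ker T_u,\qquad E(u)=\pi\deg u+2\pi\sum_js_j^2. \tag{6}$$

The degree is an integer and is continuous in $\dot H^{1/2}$, so the flow preserves it.

The next lemma is a case of Coburn's lemma [3].

**Lemma 7.** If $\deg u\ge0$, then $s_1<1$.

*Proof.* If $s_1=1$, then $\ker T_u\ne0$, and so $\ker T_{\bar u}\neq0$ by (6). Hence there are nonzero $f,h\in\mathcal H$ with $uf=\bar f$ and $\bar uh=\bar h$. Then $fh$ is a real $L^1$ function with spectrum in $[0,\infty)$, so $fh=0$. This is impossible for two nonzero holomorphic functions. ∎

**Lemma 8.** If $u\in Y^1$, then $f_j\in L^4$ and $g=2\pi\sum_js_jf_j^2$ in $L^2$.

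*Proof.* For $\eta,\zeta>0$ put $K_J(\eta,\zeta)=\sum_{j>J}s_j\hat f_j(\eta)\hat f_j(\zeta)$. Then $K_0=\widehat{\bar u}(\eta+\zeta)$. By orthogonality in $\zeta$,
$$\iint\eta|K_J|^2=4\pi^2\sum_{j>J}s_j^2[f_j]_{1/2}^2.$$
For $J=0$ this is finite because $u'\in L^2$. So $f_j\in H^{1/2}\subset L^4$, and the expression tends to $0$ as $J\to\infty$.

The Fourier transform of $g-2\pi\sum_{j\le J}s_jf_j^2$ at $n>0$ is $\int_0^nK_J(\eta,n-\eta)\,d\eta$. By Cauchy–Schwarz, its squared $L^2$ norm is at most $\iint(\eta+\zeta)|K_J|^2$, which tends to $0$. ∎

The following inequality is the key to the paper.

**Lemma 9.** Let $f,h\in\mathcal H\cap L^4$ satisfy $\Gamma_uf=sf$ and $\Gamma_uh=\sigma h$, with $s,\sigma\in(0,1]$. Put $P=uf^2$ and $Q=uh^2$. Then
$$2\int\operatorname{Im}P\,\operatorname{Im}Q\ \ge\ (1-s)(1-\sigma)\operatorname{Re}\int P\bar Q\ \ge\ 0.$$

*Proof.* Put
$$\alpha=\operatorname{Re}\!\int PQ,\quad \beta=\operatorname{Re}\!\int P\bar Q,\quad \nu=\int|P||Q|,\quad \rho_1=\operatorname{Re}\!\int P|Q|,\quad \rho_2=\operatorname{Re}\!\int|P|Q.$$
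The functions $\tilde f=uf-s\bar f=T_uf$ and $\tilde h=uh-\sigma\bar h=T_uh$ lie in $\mathcal H\cap L^4$. A product of four functions in $\mathcal H\cap L^4$ has integral zero. Apply this to $f^2\tilde h^2$, to $\tilde f^2h^2$ and to $f\tilde fh\tilde h$. Using $|u|=1$ and taking real parts, we get
$$\alpha-2\sigma\rho_1+\sigma^2\beta=0,\qquad \alpha-2s\rho_2+s^2\beta=0,\qquad \alpha-\sigma\rho_1-s\rho_2+s\sigma\nu=0.$$
The sum of the first two identities minus twice the third is $(s^2+\sigma^2)\beta=2s\sigma\nu$. In particular $\beta\ge0$.

Let $\kappa=s+\sigma-s\sigma\in(0,1]$. Eliminating $\nu,\rho_1,\rho_2$ gives
$$\begin{aligned}
0&\le2s\sigma\int(|P|-\operatorname{Re}P)(|Q|-\operatorname{Re}Q)=2s\sigma\Big(\nu-\rho_1-\rho_2+\frac{\alpha+\beta}2\Big)\\
&=(s^2+\sigma^2)\beta-s(\alpha+\sigma^2\beta)-\sigma(\alpha+s^2\beta)+s\sigma(\alpha+\beta)\\
&=\big(\kappa^2-s\sigma(1-\kappa)\big)\beta-\kappa\alpha.
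\end{aligned}$$
Hence $\alpha\le\kappa\beta$. Therefore
$$2\int\operatorname{Im}P\operatorname{Im}Q=\beta-\alpha\ge(1-\kappa)\beta=(1-s)(1-\sigma)\beta.\qquad∎$$

**Proposition 10.** Along the flow, $s_1(t)$ is nonincreasing, and

$$A:=\int_0^{T_*}\|g(t)\|_2^2\,dt\le\frac{E(u_0)-\pi d}{2(1-s_1(0))^2}<\infty. \tag{7}$$

*Proof.* The function $s_1$ is continuous on $[0,T_*)$. By (5) it is locally Lipschitz on $(0,T_*)$. Let $t$ be a point of differentiability. If $s_1(t)=0$, then $s_1'(t)=0$.

Otherwise, fix the maximizer $f_1$ at time $t$. The function $t'\mapsto s_1(t')-\operatorname{Re}\int u(t')f_1^2$ has a minimum at $t$. By (4) and Lemmas 8 and 9,
$$s_1'(t)=\operatorname{Re}\int u_tf_1^2=-4\pi\sum_js_j\int\operatorname{Im}(uf_j^2)\operatorname{Im}(uf_1^2)\le0.$$

The same lemmas give
$$\begin{aligned}
\|u_t\|_2^2&=16\pi^2\sum_{j,l}s_js_l\int\operatorname{Im}(uf_j^2)\operatorname{Im}(uf_l^2)\\
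&\ge8\pi^2(1-s_1)^2\sum_{j,l}s_js_l\operatorname{Re}\int f_j^2\,\overline{f_l^2}=2(1-s_1)^2\|g\|_2^2.
\end{aligned}$$
Integrate in time. The energy identity, the bound $E\ge\pi d$ from (6), and Lemma 7 give (7). ∎

## 4. Proof of Theorem 1

We have $\partial_{\bar w}U=-i\bar g$. So Green's formula gives

$$\int_{\mathbb R}u^2h\,dx=4\int_{\mathbb C_+}U\bar g\,h\,d^2w \tag{8}$$

for the holomorphic functions $h=gDg$ and $h=g(w)(w-\bar z)^{-2}$, $z\in\mathbb C_+$. There is no contribution from infinity, since $\|h(\cdot+iv)\|_1\to0$ as $v\to\infty$.

By (3) and (4),
$$g_t+Dg=F,\qquad F(z)=-\frac1{2\pi}\int\frac{\bar u^2\bar g}{(x-z)^2}\,dx=D\Pi(\bar u^2\bar g)(z).$$
Integrating this equation, and applying (8) to $\overline F$, we obtain

$$g(z,t)=g(z+i(t-t_0),t_0)+\int_{t_0}^tF(z+i(t-s),s)\,ds, \tag{9}$$

$$|F(z)|\le\frac2\pi\int_{\mathbb C_+}\frac{|g(w)|^2}{|w-\bar z|^2}\,d^2w. \tag{10}$$

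Formulas (4), (9) and (10) do not use finite energy. They hold for all solutions in $C_tC^2_b$.

Put $y(t)=\|g(t)\|_2^2$ and $m(t)=\|g(t)\|_\infty$. Let $|\cdot|_{1/4}$ be the Hölder seminorm of exponent $1/4$ on $\mathbb R$.

**Lemma 11.** For $0<s\le t<T_*$, with $C$ depending only on an upper bound for $A$,

$$y(t)\le Cy(s),\qquad m(t)+t^{1/4}|g(t)|_{1/4}\le C\sqrt{y(t/2)/t}. \tag{11}$$

Moreover,

$$\frac d{dt}\|u_x\|_2^2\le4m\|u_x\|_2^2. \tag{12}$$

*Proof.* Plancherel's theorem gives $\|Dg\|_{L^2(\mathbb C_+)}^2=\frac12[g]_{1/2}^2$. Together with Cauchy–Schwarz in the convolution $\hat g*\hat g$, it also gives Carleman's inequality
$$\|g^2\|^2_{L^2(\mathbb C_+)}=\frac1{4\pi}\int_0^\infty|\widehat{g^2}(n)|^2\frac{dn}n\le\frac{y^2}{4\pi}.$$
Hence (8) yields

$$\tfrac12y'=-[g]_{1/2}^2+\operatorname{Re}\int u^2gDg\le-[g]_{1/2}^2+Cy[g]_{1/2}\le-\tfrac12[g]_{1/2}^2+Cy^2. \tag{13}$$

Gronwall's inequality and (7) prove $y(t)\le Cy(s)$. Averaging over $s$ gives $ty(t)\le CA$.

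Next, for $v>0$,

$$|g(x+iv)|\le C\sqrt{y/v},\qquad |F(x+iv)|\le Cm\sqrt y\int_0^\infty\frac{dv'}{(v+v')^{3/2}}\le Cm\sqrt{y/v}. \tag{14}$$

The second bound follows from (10) by Cauchy–Schwarz on horizontal lines.

Fix $t$ and let $Y=y(t/2)$. For $t/2<t'\le t$, (9) gives
$$m(t')\le C\sqrt Y\,(t'-t/2)^{-1/2}+C\sqrt Y\int_{t/2}^{t'}(t'-s)^{-1/2}m(s)\,ds.$$
Insert this inequality into itself once and apply Gronwall's inequality. Since $tY\le C$, the result is $m(t')\le C\sqrt Y(t'-t/2)^{-1/2}$.

By Cauchy's estimate, a holomorphic function bounded by $K(\operatorname{Im}z)^{-1/2}$ has Hölder seminorm at most $CKv^{-3/4}$ on the line $\operatorname{Im}z=v$. So (9) and (14) also give
$$|g(t)|_{1/4}\le C\sqrt Y\,t^{-3/4}+CY\int_{t/2}^t(t-s)^{-3/4}(s-t/2)^{-1/2}ds\le C\sqrt Y\,t^{-3/4}.$$
This proves (11).

Finally, differentiate (4) in $x$. We have $u^2\,\overline{Du}=Du$, and the negative-frequency part of $Du$ is $-\bar g$. Therefore
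$$\frac12\frac d{dt}\|u_x\|_2^2=2\int\operatorname{Re}(ug)|u_x|^2+2\operatorname{Re}\int Du\,Dg=2\int\operatorname{Re}(ug)|u_x|^2-2[g]_{1/2}^2.$$
This implies (12). ∎

*Proof of Theorem 1.* Suppose $T_*<\infty$. By (11), $m$ is bounded on $[T_*/2,T_*)$. By (12), so is $\|u_x\|_2$. This contradicts Lemma 6(b), so $T_*=\infty$.

Put $\varepsilon(t)=C\big(\int_{t/4}^\infty y\big)^{1/2}$ with a large constant $C$. This function is nonincreasing, tends to $0$, and is at most $C\sqrt A$. Since $t\,y(t/2)\le C\int_{t/4}^{t/2}y$, (11) gives

$$t\,m(t)+t^{5/4}|g(t)|_{1/4}\le\varepsilon(t),\qquad \int_0^\infty t\,m^2\,dt\le CA. \tag{15}$$

As $|u_t|\le2m$, the assertions on $u_t$ follow.

Let $L(t)=\exp\big(2\int_1^tm\big)$. For $1\le t_1\le t$, Cauchy–Schwarz gives $\int_{t_1}^tm\le\big(\int_{t_1}^\infty sm^2ds\big)^{1/2}\sqrt{\log t}$. Combining this with (12) and Lemma 6(c), we get

$$\log L(t)=o(\sqrt{\log t}),\qquad \|\partial_x^nu(t)\|_\infty\le C_{n,u}L(t)^{2n}\quad(t\ge2). \tag{16}$$

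It remains to treat the energy. The function $G=D^{-1}g\in\dot H^{1/2}$ satisfies $[G]_{1/2}^2=E(u)-\pi d$ and $G_t+\Lambda G=\Pi(\bar u^2\bar g)$. Thus
$$[G(t)]_{1/2}\le[e^{-(t-t_1)\Lambda}G(t_1)]_{1/2}+C\Big(\int_{t_1}^\infty y\Big)^{1/2}.$$
Let $t\to\infty$ and then $t_1\to\infty$. ∎

## 5. Proof of Theorem 2

**Step 1: the profile.** Put $\gamma(t)=g(0,t)$ and define $M_t$ by
$$\partial_tM_t=\gamma M_t^2-\bar\gamma,\qquad M_1=\mathrm{id}.$$
The vector fields $\gamma z^2-\bar\gamma$ generate automorphisms of the disc, so each $M_t$ is one. From $\partial_t\log M_t'=2\gamma M_t$ we obtain, on the closed disc and for $1\le t\le s$,
$$|M_t'|\le L(t),\qquad |(M_tM_s^{-1})'|\le L(s)/L(t).$$
By (4),
$$\partial_s\big[M_tM_s^{-1}(u(x,s))\big]=(M_tM_s^{-1})'(u)\,\big[(g-\gamma)u^2-\overline{(g-\gamma)}\big].$$

Suppose $t\ge1$ and $\varepsilon(t)\le1/16$. By (15), the last expression has modulus at most $2(s/t)^{1/8}\varepsilon(t)|x|^{1/4}s^{-5/4}$. This is integrable in $s$. Hence $M_s^{-1}\circ u(s)$ converges locally uniformly to a continuous map $B:\mathbb R\to\mathbb S^1$. With $B_t=M_t\circ B$,

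$$|u(x,t)-B_t(x)|\le16\,\varepsilon(t)\,(|x|/t)^{1/4}. \tag{17}$$

**Step 2: $B$ is holomorphic.** The function $V=M_t^{-1}\circ U(t)$ is bounded, and $|\partial_{\bar w}V|\le L(t)m(t)\to0$. Apply Green's formula to $V(w)(w-\bar z)^{-3}$ and let $t\to\infty$. This gives
$$\int B(x)(x-\bar z)^{-3}dx=0\qquad(z\in\mathbb C_+).$$
So the $\bar z$-derivative of the harmonic extension of $B$ is constant. It is also $O(1/\operatorname{Im}z)$, so it vanishes.

Thus $B$ is an inner function that is continuous on $\mathbb R$. By canonical factorization, its phase has derivative
$$c+\sum_n\frac{2\operatorname{Im}z_n}{|x-z_n|^2},$$
where $c\ge0$ and the $z_n$ are its zeros. So the phase is nondecreasing, and it is bounded only if $B$ is a finite Blaschke product.

**Step 3: the degree.** Write $u=e^{i\theta}$ with $\theta$ continuous on $\mathbb R\times[1,\infty)$. Since $u_t\in L^2(\mathbb R\times(0,\infty))$,

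$$\|\theta(t)-\theta(1)\|_2=o(\sqrt t). \tag{18}$$

Let $W_t(f)=\frac2t\int_{t/2}^t(f(x)-f(-x))\,dx$. We use the lifting theorem of Boutet de Monvel and Gabber ([1]; see also [2]), transported to $\mathbb R$ by $b$. It says that a finite-energy map of degree $d$ equals $b^de^{i\varphi}$ for some real $\varphi\in\dot H^{1/2}$.

Integer-valued $H^{1/2}_{\rm loc}$ functions are constant [2], so $\theta(x,1)=2d\arctan x+\varphi(x)+\mathrm{const}$. Also
$$|W_t(\varphi)|^2\le C\int_{t/2}^t\int_{-t}^{-t/2}\frac{|\varphi(x)-\varphi(x')|^2}{(x-x')^2}\,dx'dx\to0.$$
With (18), this gives $W_t(\theta(t))\to2\pi d$.

By (17), $B_t$ has a nondecreasing phase $\psi(\cdot,t)$ within $C\varepsilon(t)$ of $\theta(t)$ on $[-t,t]$. So $W_t(\psi(\cdot,t))\to2\pi d$, and $\psi$ increases by at most $2\pi d+o(1)$ on $[-t/2,t/2]$. Since $M_t$ is a homeomorphism of the circle, the phase of $B$ increases there by at most $2\pi(d+1)+o(1)$. Hence $B$ is a finite Blaschke product.

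It follows that $|B_t'(x)|\le CL(t)(1+x^2)^{-1}$. Since $L(t)=o(t)$, we get $W_t(\psi(\cdot,t))\to2\pi\deg B$. Therefore $\deg B=d$.

Each $x$-derivative of $u(t)$ and of $B_t$ is bounded by $t^{o(1)}$. Interpolation with (17) completes the proof of (a).

**Step 4: uniform convergence.** The function $\varepsilon$ is unchanged when $u$ is translated in $x$. Steps 1 and 2, applied to all translates, show that for large $t$

$$\theta(x,t)\le\theta(x',t)+C\varepsilon(t)\qquad\text{whenever }x\le x'\le x+t. \tag{19}$$

Suppose $u_0\to c$ at infinity. For each $t>0$, $u(t)$ is uniformly continuous and $u(t)-u_0\in L^2$. So $u(t)\to c$ at infinity. In particular $\theta(\cdot,1)$ has limits at $\pm\infty$.

By (19), up to an error $C\varepsilon(t)$, the value $\theta(x,t)$ lies between the averages of $\theta(t)$ over $[x-t/2,x]$ and over $[x,x+t/2]$. By (18), these averages differ from those of $\theta(1)$ by $o(1)$, uniformly in $x$. Hence $\sup_{|x|\ge t}|u(x,t)-c|\to0$.

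On each half-line $\pm x\ge t$, $B_t$ oscillates by $O(L(t)/t)$. Together with (17), this proves (b).

**Step 5: the motion of $M_t$.** Let $g_0$ be the function (3) for $u_0$. Formula (9) with $t_0\downarrow0$ gives
$$|\gamma(t)-g_0(it)|\le\int_0^t|F(i(t-s),s)|\,ds.$$
By (10) and the inequality $|w+iv|^2\ge|w|^2+v^2$,
$$\int_0^\infty|F(iv,s)|\,dv\le\int_{\mathbb C_+}\frac{|g(w,s)|^2}{|w|}\,d^2w\le Cy(s).$$
The last step is Carleson's embedding theorem. It applies because $d^2w/|w|$ gives mass $O(l)$ to every square of side $l$. Therefore

$$\int_0^\infty|\gamma(t)-g_0(it)|\,dt\le CA. \tag{20}$$

Under the hypothesis of (c), the bound $|g_0(it)|\le\frac1{2\pi}\int|u_0-c|(x^2+t^2)^{-1}dx$ is integrable over $t\geq1$. So $\gamma\in L^1(1,\infty)$, and $M_t$ converges to an automorphism of the disc. This proves (c). ∎

## 6. Proof of Theorem 3

### Necessity

By (2), $|u(\xi_j+\mu_j,t)-u(\xi_j,t)|\to\sqrt2$. So (16) gives $1/\mu_j\le CL^2$, which proves the first claim of (b).

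If $\mu_1=O(\mu)$, it follows that
$$\Phi(s)\le C+4\int_0^se^{s'}m(e^{s'})\,ds'.$$
The integrand is in $L^2(0,\infty)$ by (15). By Hardy's inequality, $(\Phi(s)-\Phi(0))/s\in L^2(1,\infty)$. If $\Phi$ is concave, this quotient dominates $\Phi'\ge0$. This proves (b).

### Construction

Equation (1) is invariant under rotations of the target, so we may replace $\omega,\omega_\infty$ by $b,1$.

**Step 1: the data.** For $p$ in the cube $\mathcal Q=\prod_j[q_j-\delta,q_j+\delta]$, put
$$R^p(x)=\Big(\sum_j\frac1{x-p_j}\Big)^{-1},\qquad B^p=b\circ R^p.$$
Fix $\delta>0$ so small that, for all $p\in\mathcal Q$, the intervals $[p_j-\delta,p_j+\delta]$ are disjoint and contain no pole of $R^p$. The function $R^p$ maps $\mathbb C_+$ to itself and vanishes at the $p_j$. So $B^p$ is a Blaschke product of degree $k$, and $B^p=1+O(1/|x|)$.

Let $\chi\ge0$ be a mollifier supported in $[-1,1]$. For large $S$ define
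$$a=\chi*(\Phi'\mathbf 1_{[S,\infty)}),\qquad \varphi(x)=\frac\pi2\operatorname{sgn}(x)\,a(\log|x|),\qquad u_0=B^pe^{i\varphi}.$$
We write $o_S(1)$ for quantities that tend to $0$ as $S\to\infty$, uniformly in $p$.

Since $\Phi'\in L^2$, we have $\|a\|_{H^2}=o_S(1)$. The function $\varphi$ is smooth, vanishes for $|x|\le e^{S-1}$, and tends to $0$ at infinity. The substitution $|x|=e^s$, $|x'|=e^{s'}$ turns the kernel $(x-x')^{-2}$ into $\frac14\sinh^{-2}\frac{s-s'}2$ or $\frac14\cosh^{-2}\frac{s-s'}2$. Hence $[\varphi]_{1/2}\le C\|a\|_{H^1}$, and so $\|u_0-B^p\|_{Y^2}=o_S(1)$.

Consequently $\deg u_0=k$ and $E(u_0)=\pi k+o_S(1)$. Also $s_1(0)$ and $y(0)$ are $o_S(1)$. By (7), so are $A$ and $\varepsilon(1)$.

By (11), $m(t)\le C\sqrt{y(0)/t}$, so $\|u(1)-B^p\|_\infty=o_S(1)$. Then (17) at $t=1$ shows that the profile $B$ of this solution satisfies

$$B-B^p=o_S(1)\quad\text{locally uniformly on }\mathbb R. \tag{21}$$

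**Step 2: the function $\gamma$.** The function (3) vanishes for $B^p$, and
$$\bar u_0-\overline{B^p}=-i\varphi+O(\varphi^2+|\varphi|/|x|).$$
The term $-i\varphi$ contributes $-\lambda(t)/2$ to $g_0(it)$, where
$$\lambda(t)=\frac4\pi\int_0^\infty\frac{xt\,\varphi(x)}{(x^2+t^2)^2}\,dx\ge0.$$
The contribution of the other terms has $L^1(dt)$ norm at most
$$C\int\Big(\varphi^2+\frac{|\varphi|}{|x|}\Big)\frac{dx}{|x|}=o_S(1).$$
So (20) gives

$$\|\gamma+\lambda/2\|_{L^1(1,\infty)}=o_S(1). \tag{22}$$

For fixed $S$, as $T\to\infty$,
$$\int_0^T\lambda\,dt=\int\frac{a(s)\,ds}{1+e^{2(s-\log T)}}=\Phi(\log T)-\Phi(S)+o(1).$$
Indeed, the mollification of $(1+e^{2s})^{-1}$ differs from $\mathbf 1_{s<0}$ by an $L^2$ function, and a convolution of two $L^2$ functions vanishes at infinity.

Put $\ell(t)=\exp\int_1^t\lambda$. This function does not depend on $p$, and $\ell(t)\mu(t)$ converges to a positive constant.

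**Step 3: the maps $M_t$.** In the coordinate $z=b(X)$, the vector field $\gamma z^2-\bar\gamma$ becomes $(X^2-1)\operatorname{Im}\gamma-2X\operatorname{Re}\gamma$. So $b^{-1}M_tb$ is the Möbius map of the matrix $N(t)\in SL_2(\mathbb R)$ that solves
$$N'=-\begin{pmatrix}\operatorname{Re}\gamma&\operatorname{Im}\gamma\\ \operatorname{Im}\gamma&-\operatorname{Re}\gamma\end{pmatrix}N,\qquad N(1)=I.$$
The matrix $Z=\ell^{-1/2}N$ has determinant $1/\ell$. By (22),
$$Z'=\big(\operatorname{diag}(0,-\lambda)+\mathcal R\big)Z,\qquad \|\mathcal R\|_{L^1(1,\infty)}=o_S(1).$$

Since $\lambda\ge0$, we have $\|Z\|\le\exp\|\mathcal R\|_{L^1}$. So the first row of $Z$ converges and stays within $o_S(1)$ of $(1,0)$. The second row tends to $0$, by variation of constants and $\int_1^\infty\lambda=\infty$. Therefore

$$w(t):=b^{-1}(M_t^{-1}(0))=\frac{iZ_{22}-Z_{12}}{Z_{11}-iZ_{21}}\longrightarrow X_*:=-\lim\frac{Z_{12}}{Z_{11}}=o_S(1). \tag{23}$$

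Moreover, $\ell\operatorname{Im}w=(Z_{11}^2+Z_{21}^2)^{-1}$ converges to a positive constant.

**Step 4: the bubbles.** The real rational function $R=b^{-1}\circ B$ has degree $k$ and maps $\mathbb C_+$ to itself. So $R'>0$ on $\mathbb R$ away from its poles. Fix $S$ large. By (21) and (23), for each $p\in\mathcal Q$ the equation $R(x)=X_*$ has exactly one solution $x_j(p)$ in $[p_j-\delta,p_j+\delta]$.

The $k$ zeros $\xi_j(t)+i\mu_j(t)$ of $B_t$ solve $R(z)=w(t)$. We invert $R$ near $x_j(p)$; the local inverse is real on the real axis. So for large $t$ the zeros are smooth in $t$, and
$$\xi_j(t)\to x_j(p),\qquad \mu_j(t)\sim\frac{\operatorname{Im}w(t)}{R'(x_j(p))}\sim c_j\mu(t),\quad c_j>0.$$

By Theorem 2(b), $\|u(t)-B_t\|_\infty\to0$. Since $u(x,t)\to1$ as $|x|\to\infty$, this gives $B_t(\infty)\to1$.

Put $b_j=b\big(\frac{x-\xi_j}{\mu_j}\big)$, so that $B_t=B_t(\infty)\prod_jb_j$. We have $|b_j-1|\le C\mu_j/(\mu_j+|x-\xi_j|)$, and the centres stay apart. Hence

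$$\Big\|\prod_jb_j-1-\sum_j(b_j-1)\Big\|_\infty\to0. \tag{24}$$

This proves (a) with the points $x_j(p)$ in place of the $q_j$.

**Step 5: the prescribed points.** By Lemma 6(d), for each fixed $t$ the objects $u(t)$, $M_t$ and $Z(t)$ depend continuously on $p$. The two limits defining $B$ and $X_*$ are uniform in $p$:

- By (17) and $L(t)\le t^{1/8}$, we have $|M_t^{-1}(u(x,t))-B(x)|\le|x|^{1/4}t^{-1/8}$.
- From $(Z_{12}/Z_{11})'=\mathcal R_{12}/(\ell Z_{11}^2)$, we get $|Z_{12}/Z_{11}+X_*|\le C/\ell(t)$.

So $B$ and $X_*$ are continuous in $p$. Hence so is $x(p)=(x_1(p),\dots,x_k(p))$.

The continuous map $p\mapsto q+p-x(p)$ sends $\mathcal Q$ into itself. By Brouwer's theorem it has a fixed point, and there $x(p)=q$. ∎

## 7. Proof of Theorem 4

We identify maps on the circle with $2\pi$-periodic maps on $\mathbb R$, and take $L^2$ norms over one period. By [14, Theorem 1.2] there is a global weak solution with nonincreasing energy. For $t>0$ it is smooth except at finitely many points, where energy concentrates. Because the energy does not increase, the solution is strongly continuous in $H^{1/2}$ at $t=0$. So it has degree $d$ until the first singular time $T_*$.

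Take for $\mathcal H$ the closed span of $e^{i\eta x}$, $\eta\in\{\frac12,\frac32,\dots\}$, in the space of antiperiodic $L^2$ functions. It has the three properties used in §3:

- Its orthogonal complement is $\overline{\mathcal H}$.
- A product of two of its elements has only positive integer frequencies.
- Each integer $n\ge1$ has exactly $n$ representations $n=\eta+\zeta$.

So §3 holds verbatim, with sums in place of Fourier integrals, and $A<\infty$.

Estimates (12) and (13) have the same proofs, with area integrals taken over one period. Now $g$ has only frequencies $n\geq1$, so $[g]_{1/2}^2\ge y$. Thus (13) gives $y'\le-y+Cy^2$, and hence
$$y(t)\le Ce^{-(t-s)}y(s)\qquad(s\le t).$$

Formulas (9) and (10) hold on the whole half-plane. We check (14). The bound on $g$ follows from its Fourier series. For $F$, we have $\|g(\cdot+iv')\|_2\le e^{-v'}\sqrt y$, and the periodization of $(x^2+l^2)^{-1}$ has $L^2$ norm at most $C(l^{-3/2}+l^{-1})$. Using $v+v'\ge\sqrt{vv'}$, we get
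$$|F(x+iv)|\le Cm\sqrt y\int_0^\infty e^{-v'}\big((v+v')^{-3/2}+(v+v')^{-1}\big)dv'\le Cm\sqrt{y/v}.$$
Hence (11) holds. For a fixed $t_1\in(0,T_*)$ it gives $m(t)\le Ce^{-t/4}$ on $[t_1,T_*)$.

By (12), $\|u_x\|_2$ is bounded on $[t_1,T_*)$. The $Y^r$ smoothing estimates in the proof of Lemma 6 apply to periodic functions, and they then bound all derivatives. So energy does not concentrate, and $T_*=\infty$.

Since $|u_t|\le2m$, interpolation gives exponential convergence in every $C^n$. The limit is smooth and unimodular, has degree $d$, and has $g=0$. It is therefore a Blaschke product of degree $d$. ∎

## 8. Proof of Proposition 5

Write $\epsilon=\epsilon_0$, and here let $B_t=\prod_jb_j$. After a rotation of the target and a shift in time, (24) gives $\|u(t)-B_t\|_\infty\le\epsilon$ for all $t\ge0$. By (3), $|g(z)|\le\epsilon/(2\operatorname{Im}z)$. By (10) and $v+v'\ge\sqrt{vv'}$,
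$$|F(x+iv)|\le2\int_0^\infty\frac{\min(m,\epsilon/v')^2}{v+v'}\,dv'\le C\epsilon^{1/2}m^{3/2}v^{-1/2}.$$

Let $K(T)=\sup_{t\le T}t\,m(t)$. Formula (9) with $t_0=t/2$ gives
$$K\le\epsilon+C\epsilon^{1/2}K^{3/2}.$$
The function $K$ is continuous and $K(0)=0$. So $K\le2\epsilon$ if $\epsilon$ is small, and hence $|u_t|\le4\epsilon/t$.

It follows that $\|B_{t'}-B_t\|_\infty\le5\epsilon$ for $t\le t'\le2t$. By the maximum principle, $|B_t|\le5\epsilon$ at the zero $\xi_j(t')+i\mu_j(t')$ of $B_{t'}$. At this point, the factors of $B_t$ other than the $j$-th have modulus $1-o(1)$. The $j$-th factor has modulus at least
$$\frac{|\mu_j(t')-\mu_j(t)|}{\mu_j(t')+\mu_j(t)}.$$
So for small $\epsilon$ and large $t$ we have $\mu_j(t')\ge\mu_j(t)/2$. Iterating gives $\mu_j(t)\ge c/t$. ∎
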